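\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,esint}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Zr}{Z_{reg}}

\begin{document}

\title{Collapsing of special holonomy metrics along calibrated tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, if Ricci-flat manifolds with special holonomy collapse along calibrated flat tori on a set of definite volume, then they collapse with bounded curvature outside a closed subset of the limit of Hausdorff codimension at least two. The main step is an $\epsilon$-regularity theorem, valid in all dimensions, which assumes no fibration, no curvature bound and no topological condition.
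\end{abstract}

\maketitle

\section{Introduction}
In \cite{GW}, Gross and Wilson described the collapse of Ricci-flat metrics on an elliptic K3 surface. Y. Zhang and Z. Zhang \cite{ZZ} found the same behavior for the continuity method of La Nave and Tian \cite{LT} on minimal elliptic surfaces: the metrics are controlled away from finitely many fibers, the rescaled fibers become flat, and the limit is the completion of a smooth metric on the base. In both cases the fibration is known beforehand. We will show that, for Ricci-flat metrics with special holonomy, this behavior is forced once it is observed on a set of definite volume.

Let $G\subset SO(N)$ be a closed connected subgroup whose Lie algebra $\mathfrak g$ annihilates a nonzero spinor. Let $\Omega$ be a $G$-invariant $k$-form of comass one on $\R^N$, with $k\ge1$ and $n:=N-k\ge2$. By a \emph{$G$-manifold} we mean a complete Riemannian manifold with a torsion-free $G$-structure. It is Ricci-flat, and $\Omega$ defines a parallel calibration on it. The main examples are $SU(N/2)$ with the complex or special Lagrangian calibration, $G_2$ with the associative or coassociative calibration, and $Spin(7)$ with the Cayley calibration (see \cite{HL}).

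A \emph{calibrated lattice} is a discrete subgroup $\Lambda\subset\R^N$ of rank $k$ on whose span $\Omega$ restricts to a unit volume form. We identify lattices which differ by an element of $G$. The quotient $\R^N/\Lambda$ is a flat $G$-manifold, the product of $\R^n$ and a torus. A point $q$ of a $G$-manifold $(M,g)$ is \emph{$(\epsilon,\delta)$-modelled on $\Lambda$} if the ball of radius $1/\epsilon$ in $\R^N/\Lambda$ embeds in $M$, with center at $q$, so that the $G$-structure of $\delta^{-2}g$ is $\epsilon$-close to the flat one in $C^{[1/\epsilon]}$.

Let $(M_j,g_j,p_j)$ be $G$-manifolds converging in the pointed measured Gromov-Hausdorff topology to $(Z,d,\mu)$, where $\mu$ is the limit of the normalized volumes. By \cite{CN}, $Z$ has the same Euclidean tangent cone at almost every point, and this defines its dimension. We make the following assumption.
\begin{itemize}
\item[(A)] $Z$ has dimension $n$. There are $\theta>0$, a compact set $\cK$ of calibrated lattices and $\epsilon_j,\delta_j\to0$ such that the points which are $(\epsilon_j,\delta_j)$-modelled on members of $\cK$ fill at least a fraction $\theta$ of the volume of $B_1(p_j)$.
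\end{itemize}
For instance, (A) holds if a single ball in $Z$ is the limit of a semi-flat collapse with calibrated fibers. Nothing is assumed elsewhere, and the topological type of $M_j$ may vary. The main theorem of this paper is

\begin{thm}\label{main}
Assume (A). After passing to a subsequence, there is a closed set $S\subset Z$ whose complement $\Zr$ is a smooth Riemannian $n$-manifold, such that
\begin{itemize}
\item[(1)] Over every compact subset of $\Zr$ the curvature of $g_j$ is uniformly bounded, and the local universal covers converge smoothly to a $G$-structure invariant under $k$ commuting Killing fields with calibrated orbits;
\item[(2)] If $q_j\to x\in\Zr$, then $(M_j,\delta_j^{-2}g_j,q_j)$ converges smoothly to $\R^N/\Lambda_x$, where $\Lambda_x$ is a calibrated lattice whose covolume does not depend on $x$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(3)] $S$ has Hausdorff dimension at most $n-2$, the measure $\mu$ is a constant multiple of $\cH^n$, and $(Z,d,\cH^n)$ is a non-collapsed $RCD(0,n)$ space without boundary;
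\item[(4)] Any two points of $\Zr$ are joined by a minimizing geodesic contained in $\Zr$, and the Gromov-Hausdorff limit $Z$ is the metric completion of $\Zr$.
\end{itemize}
\end{thm}

It rests on the following $\epsilon$-regularity theorem.

\begin{thm}\label{eps}
For every compact set $\cK$ of calibrated lattices and all $\theta,\tau>0$ there is $\epsilon>0$ with the following property. Let $M$ be a $G$-manifold, $p\in M$ and $\delta\le\epsilon$. Suppose that $B_{1/\epsilon}(p)$ is $\epsilon$-Gromov-Hausdorff close to the ball of the same radius in $\R^n$, and that the points which are $(\epsilon,\delta)$-modelled on members of $\cK$ fill at least a fraction $\theta$ of the volume of $B_1(p)$. Then
\[
\sup_{B_1(p)}|Rm|\le\tau,
\]
and all points of $B_1(p)$ are $(\tau,\delta)$-modelled on one member of $\cK$. The tori of these models are the fibers of a harmonic submersion from an open set containing $B_1(p)$ onto a Euclidean ball.
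\end{thm}

Let us compare these results with earlier work. Cheeger, Fukaya and Gromov \cite{CFG} described collapse under a given curvature bound. For Einstein $4$-manifolds such a bound follows from the $\epsilon$-regularity theorem of Cheeger and Tian \cite{CT}, and Sun and R. Zhang \cite{SZ} classified the collapsed limits of K3 surfaces. In higher dimensions the closest result to Theorem \ref{eps} is that of Naber and R. Zhang \cite{NZ}. They bound the curvature under the assumption that short loops generate a subgroup of maximal rank $k$ in the fundamental group of the ball. In Theorem \ref{eps} this topological condition is part of the conclusion.

If the tori are complex, the conclusions of Theorem \ref{main} are largely known for a fixed Calabi-Yau manifold with a given holomorphic fibration, see \cite{GTZ,HT,STZ}. In that setting Sz\'ekelyhidi \cite{Sz} proved the $RCD$ property and the codimension two estimate, for arbitrary fibers. The corresponding convergence of the K\"ahler-Ricci flow is proved in \cite{LTZ}. All these works use the fibration.

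If $G$ is $G_2$ or $Spin(7)$, collapse along calibrated fibers was proposed by Gukov, Yau and Zaslow \cite{GYZ}, and the limiting equations in the coassociative case were found by Baraglia \cite{Ba} and Donaldson \cite{Do}. We know of no earlier regularity theorem for such a collapse. Ours covers torus fibers which shrink at a single rate. It does not cover K3 fibers.

If the tori are special Lagrangian, Kontsevich and Soibelman \cite{KS} conjectured that the limit of a maximal degeneration is a real Monge-Amp\`ere manifold outside a set of codimension two; see also \cite{GW}. For polarized degenerations, the work of Li \cite{Li1,Li2} and Blum and Liu \cite{BL} gives this structure on a set of full measure. Theorem \ref{main} shows that the predicted regularity is a consequence of (A) alone, with no polarization and no algebraic family.

\begin{cor}\label{slag}
Assume (A), with $G=SU(n)$ and $\Omega$ the special Lagrangian calibration. Then $\Zr$, whose complement has Hausdorff codimension at least two, has an oriented integral affine structure in which the metric is locally $D^2\varphi$ with $\det D^2\varphi$ constant. This applies in particular to every sequential limit of the Ricci-flat metrics in $|\log|t||^{-1}c_1(L)$ on a polarized semistable maximal degeneration $(X_t,L)$.
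\end{cor}

We do not discuss the uniqueness of the limit or its relation to the essential skeleton.

Theorem \ref{eps} is proved in Section \ref{local}, and Theorem \ref{main} and Corollary \ref{slag} in Section \ref{global}. The key observation is that the Hessian energy of a harmonic splitting map, in a region about which we know nothing, is a flux through the surrounding region fibered by tori. The spinor and the calibration make the linear part of this flux exact. This is a fiberwise version of Witten's mass identity \cite{Wi}, which was adapted to fibered ends by Dai \cite{Da} and Minerbe \cite{Mi}, and it plays the role of the transgression form in \cite{CT}.

\section{Estimates and local regularity}\label{local}
We use freely the standard analysis on manifolds with $Ric\ge0$: volume comparison, the Poincar\'e, Sobolev and Harnack inequalities for the normalized volume \cite{SC}, and the cutoff functions and splitting maps of Cheeger and Colding \cite{CC}.

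Fix a calibrated lattice $\Lambda$. Choose orthonormal coordinates $z=(x,y)\in\R^n\times\R^k$ such that $\Lambda\subset\R^k$ and $\Omega|_{\R^k}=dy^1\wedge\dots\wedge dy^k$. Put $T=\R^k/\Lambda$, and let $\B_r$ be the ball of radius $r$ in $\R^n$. The indices $i,l$ refer to $x$, the index $a$ to $y$, and capital indices to $z$. Repeated indices are summed. After changing $\Lambda$ and $\delta$ by a fixed factor, we may assume that $T$ has diameter at most $1$ and first eigenvalue larger than $1$.

Until the end of Proposition \ref{degiorgi} we take $\delta$ as the unit of length. Thus we consider a $G$-manifold $M$, a large number $R$, and a harmonic map $b:B_{10R}\to\R^n$ with $|\nabla b|\le C(N)$, where $B_r=B_r(p)$. Unless indicated otherwise, constants depend only on $G$, $\Omega$ and $\Lambda$. Set
\[
P_{il}=\langle\nabla b_i,\nabla b_l\rangle,\qquad E=|\nabla^2b|^2,\qquad V=\tfrac12\nabla|\nabla b|^2 .
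\]
The Bochner formula gives
\begin{equation}\label{bochner}
\operatorname{div}V=E,\qquad |V|\le C\sqrt E .
\end{equation}
We need a smoothing of $E$ at the scale of the torus. Choose a smooth domain $U$ with $B_{8R}\subset U\subset B_{9R}$, and solve
\begin{equation}\label{resolvent}
\cE-\Delta\cE=E\ \text{ in }U,\qquad \cE|_{\partial U}=0 .
\end{equation}

\begin{lem}\label{smoothing}
We have $0\le\cE\le C$ and $\int_U\cE\le\int_UE$. For $q\in B_{7R}$ and $\rho\le R/10$,
\[
\fint_{B_\rho(q)}(E+\cE)\le C(N,\rho)\,\cE(q).
\]
\end{lem}
\begin{proof}
The maximum principle gives $\cE\ge0$. It also gives the upper bound, since $\cE+\frac12|\nabla b|^2$ is subharmonic. The integral bound follows by integrating \eqref{resolvent}. As $\Delta\cE\le\cE$, the weak Harnack inequality bounds the average of $\cE$ on $B_{2\rho}(q)$ by $C(N,\rho)\cE(q)$. Testing \eqref{resolvent} with a cutoff function of bounded Laplacian then bounds the average of $E$.
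\end{proof}

A \emph{fiber} is a connected component $F$ of a level set of $b$. We call it \emph{$\tau$-good} if there is an embedding $\psi:\overline{\B}_{1/\tau}\times T\to B_{7R}$ with
\[
\psi(\{0\}\times T)=F,\qquad b\circ\psi=b(F)+x,
\]
such that the pulled back $G$-structure has $C^{[1/\tau]}$-distance less than $\tau$ from the flat one. Fix a small $\tau_*>0$, and let $\cG$ be the union of the $\tau_*$-good fibers. It is open, and its fibers form an $n$-manifold with local coordinates $b$. We write $\nu$ for the coarea measure on a fiber, and a bar for the average over the fiber with respect to $\nu$.

For $q\in\cG$ put $m=m(q)=(\fint_{B_{20}(q)}E)^{1/2}$. This number is small with $\tau_*$, and $m^2\le C\cE(q)$. Since $M$ is Ricci-flat,
\begin{equation}\label{hess}
\Delta\nabla^2b=Rm*\nabla^2b .
\end{equation}
So $\nabla^2b$ and its derivatives are $O(m)$ on $B_{15}(q)$. By Lemma \ref{smoothing} and interior estimates for \eqref{resolvent}, we have on $\cG$
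\begin{equation}\label{Ebounds}
E\le C\cE,\qquad C^{-1}\cE\le\overline{\cE}\le C\cE,\qquad |\nabla\overline{\cE}|+|\Delta\overline{\cE}|\le C\cE .
\end{equation}

Next we measure how far a good fiber $F$ is from the model. The embedding $\psi$ identifies $H_1(F,\mathbb Z)$ with $\Lambda$. If $\tau_*$ is small, any two such identifications differ by an element of the finite group
\[
\Gamma=\{h\in G: h|_{\R^n}=id,\ h\Lambda=\Lambda\},
\]
because as $\tau_*\to0$ the transition maps subconverge to automorphisms of the flat model which preserve $x$. Let $\alpha$ be the $\R^k$-valued harmonic $1$-form on $F$ whose period along each $v\in\Lambda$ is $v$. As $\Omega|_F$ has no zeros, the vectors $\xi$ with $(\iota_\xi\Omega)|_F=0$ form a complement to $TF$. We extend $\alpha$ by zero on this complement. Then $(db,\alpha)$ is a coframe of $M$ along $F$.

Let $\mathfrak p$ be the orthogonal complement of $\mathfrak g$ in $\mathfrak{gl}(N,\R)$. A coframe which is close to a $G$-coframe can be written uniquely as $e^wf$, with $f$ a $G$-coframe and $w\in\mathfrak p$ small. We call $w$ its \emph{deviation}. Define $u\in\mathfrak p$ to be the average over $F$ of the deviation of $(db,\alpha)$. This is a smooth function on $\cG$, constant on fibers, and well defined up to conjugation by $\Gamma$. In particular $|u|$ is well defined.

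\begin{lem}\label{compact}
For every $\tau>0$ there is $\tau'>0$ such that, if $R\ge1/\tau'$, then every fiber in $\cG$ which meets $B_{6R}$ and satisfies $|u|^2+\overline{\cE}\le\tau'$ is $\tau$-good.
\end{lem}
\begin{proof}
Take a sequence of such fibers with $\tau'\to0$, and base points on them. By Lemma \ref{smoothing}, the average of $E$ tends to zero on balls of any fixed radius. So $P$ tends to a constant matrix, which is positive definite since the fibers are good. By \cite{CC}, a subsequence converges to a product $\R^n\times Y$, and $b$ converges to an affine function of the first factor. The limit of the fibers is open and closed in $Y$. Hence $Y$ is a Ricci-flat torus, and therefore flat. There is no collapse, so the convergence is smooth on compact sets \cite{An,Co}. In the limit the coframe $(db,\alpha)$ is parallel and its deviation is $\lim u=0$. It therefore identifies the limit with $\R^N/\Lambda$, and $b$ with $x$ up to a constant.
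\end{proof}

The next lemma shows that $u$ is harmonic up to a quadratic error. We write $\langle\cdot\rangle$ for the average over $T$ with respect to $dy$.

\begin{lem}\label{coords}
Let $F\subset\cG$ be a fiber and $q\in F$. Then at $q$
\begin{equation}\label{uharm}
|\nabla u|\le Cm,\qquad|\Delta u|\le Cm^2 .
\end{equation}
Moreover, a neighborhood of $F$ has coordinates $(x,y)\in\B_1\times T$, with $x=b-b(F)$, in which the deviation $w$ of $(dx,dy)$ is small and
\begin{equation}\label{uw}
\|\partial w\|_{C^1}\le Cm,\qquad \|u-\langle w\rangle\|_{C^1}\le Cm^2 .
\end{equation}
\end{lem}
\begin{proof}
The estimates below hold in $C^s$ for any fixed $s$, if $\tau_*$ is small. The second fundamental form of $F$ and the tensors $Rm(\nabla b_i,\cdot,\cdot,\cdot)$ are controlled by $\nabla^2b$ and $\nabla^3b$, so they are $O(m)$. By the Gauss equation, $Ric_F=O(m)$. The form $\alpha$ integrates to a diffeomorphism $y:F\to T$. In these harmonic coordinates the induced metric $h$ satisfies
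\[
\Delta_Fh^{ac}=2Ric_F^{ac}+\partial h*\partial h .
\]
As $\partial h$ is small, the last term can be absorbed in the Schauder estimate, and $\partial h=O(m)$. This applies to the nearby fibers too, so $Rm=O(m)$ on $B_{10}(q)$.

The orthogonal lifts of the coordinate vector fields of $\R^n$ have covariant derivative $O(m)$. Transporting $y$ along the lifts of the rays from $b(F)$, we obtain coordinates on $\B_4\times T$ with $\partial g=O(m)$. Then $\Delta y=O(m)$, and we correct $y$ by solving a Dirichlet problem. This gives harmonic coordinates on $\B_3\times T$ with $\partial g=O(m)$. Since the $G$-structure is parallel, $\partial w=O(m)$.

The coframe $dz$ satisfies $\nabla dz=O(m)$, and $\nabla^*\nabla dz=0$ because $Ric=0$. Its deviation is a smooth $G$-invariant function of its matrix in a $G$-frame. Hence $\Delta w=O(m^2)$. We freeze the coefficients of $\Delta=g^{AB}\partial_A\partial_B$ at $q$ and average over $T$, and get
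\begin{equation}\label{avg}
g^{il}(q)\,\partial_i\partial_l\langle w\rangle=O(m^2).
\end{equation}
The value of $u$ on a fiber is a smooth functional of $w(x,\cdot)$ which is invariant under the translations of $T$. At a constant function its derivative is translation invariant, so it vanishes on functions of mean zero. If $\mathcal U$ denotes the restriction of this functional to constants, Taylor's theorem gives
\begin{equation}\label{taylor}
u=\mathcal U(\langle w\rangle)+O(m^2)\quad\text{in }C^2 .
\end{equation}
Together with \eqref{avg} this proves \eqref{uharm}.

It remains to adjust $y$. Let $\upsilon=dy^1\wedge\dots\wedge dy^k$ and write
\[
\Omega=\Omega_0\,\upsilon+\Omega^a_i\,dx^i\wedge\iota_{\partial/\partial y^a}\upsilon+\cdots,
\]
where the omitted terms contain at least two factors $dx$. Averaging $d\Omega=0$ over $T$, we see that $\langle\Omega_0\rangle$ is constant and that $\langle\Omega^a_i\rangle dx^i/\langle\Omega_0\rangle=d\phi^a$ for some functions $\phi^a(x)$. Here $\partial\phi$ is small and $\partial^2\phi=O(m)$. Replace $y$ by $y+\phi(x)$. Then $\partial w=O(m)$ and \eqref{taylor} still hold, and now $\langle\Omega^a_i\rangle=0$. The coefficients $\Omega_i^a$ are smooth functions of $w$, so their values at $\langle w\rangle$ are $O(m^2)$. For constant $w$ we have $\alpha^a=dy^a+(\Omega^a_i/\Omega_0)dx^i$. Thus $\mathcal U(\langle w\rangle)=\langle w\rangle+O(m^2)$, and \eqref{uw} follows.
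\end{proof}

We now compute the flux of $V$. For an elliptic fibration the following identity is essentially the Cauchy-Riemann equation for the period of the fibers.

\begin{lem}\label{flux}
There is a $\Gamma$-invariant linear map $\cB$ from $\mathfrak p$ to the skew $n\times n$ matrices such that, for every fiber $F\subset\cG$,
\begin{equation}\label{fluxeq}
\int_Fdb_l(V)\,d\nu=Vol(T)\,\partial_i\cB_{il}(u)+O(|u|m+m^2).
\end{equation}
\end{lem}
\begin{proof}
Let $\sigma$ be a unit spinor annihilated by $\mathfrak g$, and let $\Phi$ be the $G$-invariant $4$-form given by $\Phi_{ABCD}=\langle e_Ae_Be_Ce_D\sigma,\sigma\rangle$ for distinct indices. For $X\in\mathfrak g$, take the real part of $\langle e_Ae_BX_{CD}e_Ce_D\sigma,\sigma\rangle=0$, where $A\neq B$. Clifford multiplication by a $2$-form is skew-Hermitian, so we obtain
\begin{equation}\label{instanton}
X_{AB}=\tfrac12\Phi_{ABCD}X_{CD}.
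\end{equation}

Use the coordinates of Lemma \ref{coords} and write $dz=e^wf$. On $F$ we have $|w|\le|u|+Cm$. We write $\approx$ for equality up to $O(|u|m+m^2)$. The Levi-Civita connection form $\varpi_{C,AB}f^C$ of $f$ takes values in $\mathfrak g$. Since $f=e^{-w}dz$, the structure equation gives
\begin{equation}\label{structure}
\partial_Cw_{AB}-\partial_Bw_{AC}\approx\varpi_{C,AB}-\varpi_{B,AC}.
\end{equation}
Its trace is $\partial_Aw_{AB}-\partial_B\operatorname{tr}w\approx\varpi_{A,AB}$. Its totally skew part shows that $\varpi_{A,CD}$ and $\partial_Aw_{CD}$ have the same totally skew part, up to the allowed error. By \eqref{instanton},
\begin{equation}\label{one}
\partial_Aw_{AB}-\partial_B\operatorname{tr}w\approx\tfrac12\Phi_{ABCD}\,\partial_Aw_{CD}.
\end{equation}
To first order, $g^{AB}=\delta_{AB}+w_{AB}+w_{BA}$ and $\sqrt{\det g}=1-\operatorname{tr}w$. So $\Delta x^l=0$ gives
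\begin{equation}\label{two}
\partial_A(w_{Al}+w_{lA})\approx\partial_l\operatorname{tr}w .
\end{equation}
Take $B=l$ in \eqref{one}, multiply by $2$, subtract \eqref{two} and average over $T$. The derivatives in $y$ drop out, and we get
\begin{equation}\label{three}
\partial_l\langle\operatorname{tr}w\rangle\approx\partial_i\cB_{il}(\langle w\rangle),\qquad \cB_{il}(w):=w_{il}-w_{li}-\Phi_{ilCD}w_{CD}.
\end{equation}
The matrix $\cB$ is skew. It is $\Gamma$-invariant because $\Gamma$ preserves $\Phi$ and fixes $\R^n$.

Since $\R^k$ maximizes $\Omega$ among unit $k$-planes, $\Omega$ vanishes on one vector from $\R^n$ and $k-1$ vectors from $\R^k$. Therefore $\Omega_0=1-w_{aa}+O(|w|^2)$. As $\langle\Omega_0\rangle$ is constant, $\partial_l\langle w_{aa}\rangle\approx0$. So we may replace $\operatorname{tr}w$ by $w_{ii}$ in \eqref{three}. Finally $|\nabla b|^2=g^{ii}$, so $db_l(V)\approx\partial_lw_{ii}$. Now \eqref{fluxeq} follows from \eqref{uw}.
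\end{proof}

Conversely to \eqref{uharm}, the gradient of $u$ accounts for almost all of the energy.

\begin{lem}\label{visible}
There is a constant $C$ with the following property. For every $\kappa>0$ there is $\tau'>0$ such that, if $R\ge1/\tau'$, then
\[
E\le C|\nabla u|^2+\kappa\cE
\]
at all points of $\cG\cap B_{6R}$ where $|u|^2+\overline{\cE}\le\tau'$.
\end{lem}
\begin{proof}
In the coordinates of Lemma \ref{coords} the components of $\nabla^2b$ are Christoffel symbols. By \eqref{uw}, their averages over $T$ are $O(|\nabla u|+m^2)$. Since $m^4\le Cm^2\cE$, it suffices to prove that their oscillation on the fiber through $q$ is $o(\sqrt{\cE(q)})$ as $\tau'\to0$. We may assume $\cE(q)>0$.

Take a sequence with $\tau'\to0$. By Lemma \ref{compact} the manifolds, pointed at $q$, converge smoothly to $\R^n\times T$. By Lemma \ref{smoothing} and \eqref{hess}, the tensors $\nabla^2b/\sqrt{\cE(q)}$ subconverge smoothly to a harmonic tensor $H$. The functions $\cE/\cE(q)$ subconverge to a nonnegative solution of $(1-\Delta)\cE_\infty=|H|^2$. The Green function of $1-\Delta$ on $\R^n\times T$ is at least $ce^{-2|x|}$, so
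\[
\int e^{-2|x|}|H|^2<\infty .
\]
A nonconstant Fourier mode $\hat H(x)$ of $H$ solves $\Delta\hat H=\lambda\hat H$ with $\lambda>1$. Testing this equation with $\phi^2\hat H$ gives $\lambda\int\phi^2|\hat H|^2\le\int|\nabla\phi|^2|\hat H|^2$. Letting $\phi$ tend to $e^{-|x|}$, we find $\hat H=0$. So $H$ does not depend on $y$.
\end{proof}

We can now build a subsolution. As in the theory of harmonic maps \cite{HKW}, we use the squared distance to a fixed point of the target. Put
\[
D=|u|^2+\lambda\overline{\cE}\ \text{ on }\cG,\qquad D=+\infty\ \text{ outside }\cG .
\]
By \eqref{Ebounds} and \eqref{uharm}, $\Delta D\ge2|\nabla u|^2-C(|u|+\lambda)\cE$. Using Lemma \ref{visible}, we can fix constants $c_0,\lambda>0$ such that, for every sufficiently small $\tau_1$ and all $R\ge R_0(\tau_1)$,
\begin{equation}\label{D}
\Delta D\ge c_0\big(E-\tfrac18\cE\big),\qquad|\nabla D|^2\le CD\cE,\qquad\cE\le CD
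\end{equation}
on $\{D\le\tau_1\}\cap B_{6R}$. By Lemma \ref{compact} we may assume that the fibers meeting this set are $\tau_*/2$-good. The set is then closed in $B_{6R}$.

Let $\kappa>0$ be a small constant, to be fixed in the next proof, and put $\tau_0=e^{-2/\kappa}\tau_1$. Choose a smooth function $\eta:[0,\infty]\to[0,1]$ with
\[
\eta=1\text{ on }[0,\tau_0],\qquad\eta=0\text{ near }[\tau_1,\infty],\qquad|s\eta'(s)|\le\kappa .
\]
We abbreviate $\eta(D)$ to $\eta$, and set
\[
\zeta=\int_0^D\eta(s)\,ds,\qquad W=\zeta+\tfrac{c_0}{2}\cE .
\]
These functions are smooth and bounded on all of $B_{6R}$, and $|\nabla\zeta|^2\le C\cE$. Note that $D\ge\tau_0$ implies $W\ge\tau_0$, and that $W\le\tau_0$ implies $D\le\tau_0$.

\begin{prop}\label{master}
For every Lipschitz function $\chi\ge0$ supported in $B_{5R}$,
\begin{equation}\label{mastereq}
\int\langle\nabla\chi,\nabla W\rangle+\frac{c_0}{4}\int\chi(E+\cE)\le C\int_{\{W\ge\tau_0\}}|\nabla\chi|\sqrt{E+\cE}.
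\end{equation}
\end{prop}
\begin{proof}
By \eqref{D},
\begin{equation}\label{m1}
\Delta\zeta=\eta\Delta D+\eta'(D)|\nabla D|^2\ge c_0\eta E-\big(\tfrac{c_0}{8}+C\kappa\big)\cE .
\end{equation}
We must recover the missing energy $(1-\eta)E$. Let $I$ be the integral on the right of \eqref{mastereq}. By \eqref{bochner},
\begin{equation}\label{m2}
\int\chi(1-\eta)E\le CI+\int\chi\langle\nabla\eta,V\rangle .
\end{equation}
The function $\eta$ is constant on the fibers of $\cG$. Its gradient vanishes outside $\{\tau_0\le D\le\tau_1\}$, and
\[
|\nabla\eta|\le C\kappa\sqrt{\cE/D}\le C\kappa .
\]
By the Poincar\'e inequality on the fibers, replacing $\chi$ by $\bar\chi$ in the last integral of \eqref{m2} changes it by at most $CI$. We then integrate over the fibers and apply Lemma \ref{flux}. The error in \eqref{fluxeq} is $O(\sqrt{D\cE})$, so it contributes at most $C\kappa\int\chi\cE$. The main term is $Vol(T)$ times an integral over the space of fibers,
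\[
\int\bar\chi\,\partial_l\eta\,\partial_i\cB_{il}(u)\,db=-\int\partial_i\bar\chi\,\partial_l\eta\,\cB_{il}(u)\,db .
\]
Here we used that $\cB(u)$ is single-valued and skew. Now $|\nabla\eta||\cB(u)|\le C\kappa\sqrt{\cE}$, and the coordinates of Lemma \ref{coords} show that $|\nabla\bar\chi|\le C(\overline{|\nabla\chi|}+\sqrt{\cE}\,\bar\chi)$. Hence
\begin{equation}\label{m3}
\int\chi(1-\eta)E\le CI+C\kappa\int\chi\cE .
\end{equation}
The constants do not depend on $\kappa$. We fix $\kappa$ so small that \eqref{m1} and \eqref{m3} give
\[
\int\langle\nabla\chi,\nabla\zeta\rangle+c_0\int\chi\big(E-\tfrac14\cE\big)\le CI .
\]
Adding $c_0/2$ times the weak form of \eqref{resolvent} gives \eqref{mastereq}.
\end{proof}

Although $W$ is not known to be subharmonic, \eqref{mastereq} is enough for De Giorgi's iteration.

\begin{prop}\label{degiorgi}
There is $a_*>0$, depending on $\tau_1$ but not on $R$, such that if $\{W>\tau_0/2\}$ fills at most a fraction $a_*$ of $B_{4R}$, then $W\le\tau_0$ on $B_{2R}$.
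\end{prop}
\begin{proof}
For integers $s\ge0$ put $r_s=(2+2^{1-s})R$ and $t_s=(1-2^{-s-1})\tau_0$, and let
\[
a_s=Vol(\{W>t_s\}\cap B_{r_s})/Vol(B_{4R}).
\]
Choose a cutoff function $\phi$, equal to $1$ on $B_{r_{s+1}}$ and supported in $B_{r_s}$, with $|\nabla\phi|^2+|\Delta\phi|\le C^{s+1}R^{-2}$. Let $h(t)=\min\{(t-t_s)_+,\tau_0-t_s\}$, and let $\tilde h$ be its primitive with $\tilde h(0)=0$. Take $\chi=\phi^2h(W)$ in \eqref{mastereq}. The first term is
\[
\int\phi^2|\nabla h(W)|^2-\int\tilde h(W)\Delta\phi^2 .
\]
Almost everywhere on $\{W\ge\tau_0\}$ we have $\nabla h(W)=0$. So the right hand side is at most
\[
\frac{c_0}4\int\chi(E+\cE)+C\int h(W)|\nabla\phi|^2 .
\]
Since $h(W)$ and $\tilde h(W)$ are bounded and vanish where $W\le t_s$, we obtain
\[
R^2\fint_{B_{4R}}|\nabla(\phi h(W))|^2\le C^{s+1}a_s .
\]
Where $W>t_{s+1}$ we have $h(W)\ge2^{-s-2}\tau_0$. The Sobolev inequality now gives
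\[
a_{s+1}\le C(\tau_0)^{s+1}a_s^{N/(N-2)} .
\]
Thus $a_s\to0$ if $a_0$ is small.
\end{proof}

We return to the original unit of length. The passage from torus bundles to invariant limits is standard (compare \cite{CFG,NZ}), and we include the short argument.

\begin{lem}\label{covers}
Let $b_j:\cT_j\to\B$ be harmonic torus bundles over a ball, defined on open subsets of $G$-manifolds. Suppose that all fibers are $\tau$-good at the scale $\delta_j$, for lattices in a compact set $\cK$ and $\tau=\tau(\cK)$ small. Suppose that $B_{\rho_j}(q_j)\Subset\cT_j$, that $|Rm|\le C\rho_j^{-2}$ on this ball, and that $\delta_j/\rho_j\to0$. Rescale so that $\rho_j=1$. Then the unit balls around lifts of $q_j$ in the universal covers of $\cT_j$ subconverge smoothly, with their $G$-structures, and $b_j-b_j(q_j)$ converges to a harmonic submersion $b$. The limit has $k$ commuting Killing fields which preserve the $G$-structure and span $\ker db$.
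\end{lem}
\begin{proof}
The lifted fibers are uniformly bi-Lipschitz to $\R^k$, and $b_j$ is almost a Riemannian submersion. By the coarea formula the lifted balls have volume bounded below. The curvature bound, \cite{CGT} and elliptic regularity give smooth subconvergence. Let $\gamma_1,\dots,\gamma_k$ be the deck transformations given by a basis of the lattice of bounded length. They are commuting automorphisms which preserve $b_j$ and have displacement $O(\delta_j)$. Hence the vector fields $q\mapsto\delta_j^{-1}\exp_q^{-1}(\gamma_aq)$ subconverge smoothly to commuting Killing fields $K_a$ which preserve $b$ and the $G$-structure. They are independent at every point, because the fibers are good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eps}]
Consider a sequence $(M_j,p_j,\delta_j)$ satisfying the hypotheses with $\epsilon_j\to0$. It suffices to prove the conclusion along a subsequence. By \cite{CC} there are harmonic maps $b_j:B_{10}(p_j)\to\R^n$ with
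\[
|\nabla b_j|\le C(N),\qquad\fint_{B_{10}(p_j)}\big(|P-id|+|\nabla^2b_j|^2\big)\to0 .
\]
Let $A_j\subset B_1(p_j)$ be the set of modelled points. By the maximal inequality, after discarding a vanishing fraction of the volume, $\sup_{s\le1}\fint_{B_s(q)}|P-id|\to0$ uniformly for $q\in A_j$. So at the scale $\delta_j$, near any $q\in A_j$, the pair $(M_j,b_j)$ is asymptotic to a model $\R^N/\Lambda$, with $\Lambda\in\cK$, together with a linear Riemannian submersion onto $\R^n$. Such pairs form a compact set. After passing to a subsequence, one of them has the property that each of its neighborhoods accounts for a fraction of $B_1(p_j)$ which is bounded below for large $j$. We take this pair as the model $(\R^n\times T,x)$ of this section.

Fix any small $\tau_1$, and rescale so that $\delta_j=1$ and the unit ball becomes $B_R$. By Lemma \ref{smoothing}, $R^2\fint_{B_{4R}}\cE\to0$. By the choice of the model, $\zeta\le\tau_0/8$ on a fraction of $B_{4R}$ which is bounded below independently of $j$. Since $|\nabla\zeta|^2\le C\cE$, the Poincar\'e inequality shows that the fraction of $B_{4R}$ on which $W>\tau_0/2$ tends to zero. By Proposition \ref{degiorgi}, $D\le\tau_0$ on $B_{2R}$ for large $j$. As $\tau_1$ is arbitrary, Lemma \ref{compact} shows that, in the original scale, all fibers meeting $B_2(p_j)$ are $\tau_j$-good with $\tau_j\to0$. In particular
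\begin{equation}\label{unif}
\sup_{B_2(p_j)}\big(|P-id|+\delta_j^2|Rm|\big)\to0 .
\end{equation}
Lifting rays, we see that the component $\cT_j$ of $\{|b_j-b_j(p_j)|<3/2\}$ through $p_j$ is a torus bundle over a ball, and that it contains $B_{7/5}(p_j)$.

It remains to bound the curvature. Suppose that $\sup_{B_1(p_j)}|Rm|\ge\tau$. Put $s(q)=6/5-d(p_j,q)$, let $q_j$ maximize $s^2|Rm|$ on $\{s\ge0\}$, and let
\[
\rho_j=\min\{|Rm|(q_j)^{-1/2},\ s(q_j)/2\}.
\]
Then $|Rm|\le4\rho_j^{-2}$ on $B_{\rho_j}(q_j)$, and $\rho_j^2|Rm|(q_j)\ge\min\{1,\tau/100\}$. By \eqref{unif}, $\delta_j/\rho_j\to0$. Lemma \ref{covers} gives a limit which is not flat. On the other hand $P=id$ on this limit, so $\nabla^2b=0$ by the Bochner formula, and the limit is locally the product of $\R^n$ and a level set. The level sets have a commuting frame of Killing fields, so they are flat. This contradiction completes the proof.
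\end{proof}

\section{Dimension bounds and the Gromov-Hausdorff limit}\label{global}
We now assume (A). Call a ball in $Z$ \emph{regular} if it is the limit of balls in $M_j$ which lie in torus bundles as in Lemma \ref{covers}, with $\rho_j$ independent of $j$, if the convergence in that lemma holds along the whole sequence, and if the orbits of the Killing fields are calibrated. By a diagonal argument over a countable base of balls, we may assume that every ball of the base which is regular along some subsequence is regular. Let $\Zr$ be the union of the regular balls, and let $S=Z\setminus\Zr$.

Locally $\Zr$ is the quotient of the limit in Lemma \ref{covers} by the fields $K_a$, so it is a smooth Riemannian $n$-manifold. If $q_j\to x\in\Zr$, then $(M_j,\delta_j^{-2}g_j,q_j)$ converges to $\R^N/\Lambda_x$, where $\Lambda_x$ is generated by the vectors $K_a$ at a point over $x$. By Cartan's formula $\Omega(K_1,\dots,K_k)$ is constant. So the covolume of $\Lambda_x$ is locally constant, the orbits are minimal, and $\mu$ is locally a constant multiple of the Riemannian volume.

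Let $\ell(x)$ be the length of a shortest nonzero vector of $\Lambda_x$. It is locally the minimum of finitely many functions $|K|$, where $K$ is an integral combination of the $K_a$. By Mahler's theorem, the calibrated lattices of given covolume with $\ell\ge c>0$ form a compact set.

\begin{lem}\label{limit}
Let $\cK$, $\theta$ and a small $\tau$ be given, and let $\epsilon$ be as in Theorem \ref{eps}. Let $x_j\to x$. Suppose that $B_{r/\epsilon}(x)$ is $\epsilon r/2$-close to a ball in $\R^n$, and that for large $j$ at least a fraction $\theta$ of $B_r(x_j)$ is $(o(1),\delta_j)$-modelled on members of $\cK$. Then $B_r(x)\subset\Zr$, and all points of the flat manifolds $\R^N/\Lambda_y$, $y\in B_r(x)$, are $(2\tau,1)$-modelled on one member of $\cK$.
\end{lem}
\begin{proof}
Theorem \ref{eps} and Lemma \ref{covers} give everything except that the orbits are exactly calibrated. The function
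\[
|\Omega(K_1,\dots,K_k)|/|K_1\wedge\dots\wedge K_k|
\]
is real analytic on $B_r(x)$, since the limit metric upstairs is Einstein. It equals $1$ at the limits of modelled points, which form a set of positive measure. So it equals $1$ everywhere.
\end{proof}

It follows that $\Zr\neq\emptyset$. Indeed, the normalized volumes of the modelled sets in (A) subconverge to a measure $a\mu$, with $0\le a\le1$ not identically zero. We apply Lemma \ref{limit} to a small ball around a Lebesgue point of $a$ at which $a>0$ and the tangent cone is $\R^n$.

\begin{lem}\label{radius}
For every compact set $\cK$ of calibrated lattices there is $\epsilon>0$ with the following property. Suppose that $y\in\Zr$, $\Lambda_y\in\cK$, and $B_s(y)$ is $\epsilon s$-close to a ball in $\R^n$ for all $s\le r_0$. Then $B_{\epsilon r_0}(y)\subset\Zr$.
\end{lem}
\begin{proof}
Let $\cK'$ be a compact neighborhood of $\cK$. Let $\rho\in(0,\epsilon r_0]$ be the largest radius such that $B_\rho(y)$ lies in $\Zr$ and has all its lattices in $\cK'$. The ball $B_{\rho/2}(y)$ fills a fraction at least $4^{-N}$ of $B_{2\rho}(y)$. If $\epsilon$ is small, Lemma \ref{limit} applies to $B_{2\rho}(y)$ with $\cK'$, $\theta=5^{-N}$ and a small $\tau$. So this ball lies in $\Zr$ and its lattices are close to $\Lambda_y$. For a suitable $\tau$ they belong to $\cK'$. By maximality, $\rho=\epsilon r_0$.
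\end{proof}

We next spread the regularity along geodesics, as Colding and Naber did for non-collapsed limits. We use their H\"older estimate \cite[Theorem 1.1]{CN} in the following form. Let $\gamma$ be a limit of minimizing geodesics of $M_j$, and let $J$ be a compact interval in the interior of its domain. Then there are $C,\beta,r_0>0$ such that
\begin{equation}\label{holder}
d_{GH}\big(B_r(\gamma(s)),B_r(\gamma(s'))\big)\le Cr|s-s'|^\beta\qquad(s,s'\in J,\ r\le r_0).
\end{equation}

\begin{prop}\label{convex}
Let $\gamma:[0,L]\to Z$ be a limit of unit speed minimizing geodesics, with $\gamma(0)\in\Zr$. Then $\gamma([0,L))\subset\Zr$. Consequently $\mu(S)=0$, and parts (1), (2) and (4) of Theorem \ref{main} hold.
\end{prop}
\begin{proof}
Suppose that $s_0<L$ is the first time at which $\gamma$ meets $S$. We first bound $\ell$ from below on $\gamma([0,s_0))$. The orbits are minimal and the total space is Ricci-flat. So O'Neill's formula shows that $Ric_{\Zr}(\xi,\xi)$ is at least the squared norm of the second fundamental form of the orbits in the direction $\xi$. In particular
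\begin{equation}\label{oneill}
Ric_{\Zr}(\xi,\xi)\ge(\xi\log|K|)^2
\end{equation}
for each nonzero constant combination $K$ of the $K_a$.

Since $\gamma$ is minimizing, the exponential map at $\gamma(0)$ defines a smooth radial function $\rho$ near each $\gamma(s)$, $0<s<s_0$. It satisfies $L-\rho\le d(\gamma(L),\cdot)$, with equality along $\gamma$. The Laplacian comparison theorem passes from $M_j$ to $Z$, and gives $\Delta\rho(\gamma(s))\ge-(N-1)/(L-s)$. Along $\gamma$ we have $(\Delta\rho)'+Ric_{\Zr}(\dot\gamma,\dot\gamma)\le0$. Hence
\[
\int_{s_0/2}^{s_0}Ric_{\Zr}(\dot\gamma,\dot\gamma)\,ds\le\Delta\rho(\gamma(s_0/2))+\frac{N-1}{L-s_0}<\infty .
\]
By \eqref{oneill}, $\log\ell$ is bounded on $\gamma([0,s_0))$. So the lattices along this arc lie in a compact set. Let $\epsilon$ be the corresponding constant of Lemma \ref{radius}.

Fix $s'<s_0$ close to $s_0$. All sufficiently small balls around the smooth point $\gamma(s')$ are almost Euclidean. By \eqref{holder} there is $r_1>0$ such that $B_r(\gamma(s))$ is $\epsilon r$-close to a Euclidean ball for all $r\le r_1$ and all $s\in(s',s_0)$. Lemma \ref{radius} gives $B_{\epsilon r_1}(\gamma(s))\subset\Zr$ for these $s$, which is absurd as $s\to s_0$.

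Let $x_j\to x\in\Zr$, $r>0$ and $0<t<1$. Consider the points at relative position $t$ on the minimizing geodesics from $x_j$ to points of $B_r(x_j)$. By volume comparison they fill at least a fraction $t^N$ of $B_r(x_j)$. Their limits lie in $\Zr$ by the first part of the proof. Letting $t\to1$ gives $\mu(S)=0$, so $\Zr$ is dense. Any two points of $Z$ are joined by a limit of minimizing geodesics, which proves (4). In particular $\Zr$ is connected and the covolume is constant. Parts (1) and (2) now follow from the definition of $\Zr$.
\end{proof}

Let $\mathcal R\subset Z$ be the set of points whose tangent cones are $\R^n$. It contains $\Zr$.

\begin{prop}\label{rcd}
The measure $\mu$ is a multiple of $\cH^n$, and $Z$ is a non-collapsed $RCD(0,n)$ space without boundary. In particular $\dim_{\cH}(Z\setminus\mathcal R)\le n-2$.
\end{prop}
\begin{proof}
As a limit of Ricci-flat manifolds, $Z$ is an $RCD(0,N)$ space. By \cite[Theorem 3.3.8]{Gi}, test functions satisfy $\Gamma_2(f)\ge|\operatorname{Hess}f|^2\mu$. On $\Zr$ the Hessian and the Laplacian are the Riemannian ones, so $|\operatorname{Hess}f|^2\ge(\Delta f)^2/n$ almost everywhere. This Bochner inequality implies $RCD(0,n)$ by \cite{EKS}. The Bishop-Gromov inequality then gives $\cH^n\le C\mu$ locally. So $\cH^n(S)=0$, and $\mu$ is a multiple of $\cH^n$.

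By the stratification theorem of \cite{DG}, outside a set of Hausdorff dimension at most $n-2$, every point of $Z\setminus\mathcal R$ has a half-space as a tangent cone. These are the boundary points, and we must exclude them. Suppose that the rescalings of $Z$ at $x$ by $r_i^{-1}$ converge to a half-space $H\subset\R^n$, with $x$ going to the origin. For $j_i$ large enough, the manifolds $(M_{j_i},r_i^{-2}g_{j_i})$ converge to $H$ too. Choose smooth maps $b$ from their balls of radius $20$ to $\R^n$ which converge uniformly to the coordinates. We may take them to be harmonic splitting maps on balls converging to a small ball $\B'$ in the interior of $H\cap\B_2$.

Over $\B_{10}$ the map $b$ is proper and misses a fixed open set. Let $\phi\geq0$ be a bump function supported in $\B'$. Then $\phi\,dx^1\wedge\dots\wedge dx^n$ is cohomologous, with compact support in $\B_{10}$, to a form supported in that open set. By Stokes' theorem,
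\begin{equation}\label{stokes}
\int\phi(b)\,\Theta=0,\qquad\Theta:=*(db_1\wedge\dots\wedge db_n\wedge\Omega).
\end{equation}
Over $\B'$ we have $|\nabla\Theta|\le C|\nabla^2b|$, so $\Theta$ is asymptotically constant by the Poincar\'e inequality. For fixed $i$ and $j\to\infty$, harmonic maps with bounded gradient subconverge over $\Zr$ to maps which are constant on the calibrated orbits. For such maps $|\Theta|=\sqrt{\det P}$. Since $\mu(S)=0$, we have $|\Theta|\to1$ in measure over $\B'$ if $j_i$ is chosen large enough. This contradicts \eqref{stokes}.
\end{proof}

The set $S\cap\mathcal R$ can be nonempty, so one more estimate is needed for part (3). We first identify it.

\begin{lem}\label{cusp}
A point $x\in\mathcal R$ belongs to $S$ if and only if $\ell(y)\to0$ as $y\to x$ in $\Zr$.
\end{lem}
\begin{proof}
If $x\in\Zr$ then $\ell$ is continuous and positive near $x$. Conversely, suppose that $y_i\to x$ and $\ell(y_i)\ge c>0$. The lattices $\Lambda_{y_i}$ lie in a compact set. Let $\epsilon$ be given by Lemma \ref{radius}. By volume convergence, the Bishop-Gromov inequality and volume rigidity \cite{DG}, there is $r_0>0$ such that $B_s(y)$ is $\epsilon s$-close to a Euclidean ball for all $y$ near $x$ and all $s\le r_0$. So $x\in B_{\epsilon r_0}(y_i)\subset\Zr$ for large $i$.
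\end{proof}

\begin{prop}\label{dimension}
$\dim_{\cH}(S\cap\mathcal R)\le n-2$.
\end{prop}
\begin{proof}
Fix $\beta\in(0,1)$ and put $t=n-2+\beta$. We claim that, for every $x\in\mathcal R$,
\begin{equation}\label{content}
\cH^t_\infty\big(S\cap\mathcal R\cap B_r(x)\big)=o(r^t)\qquad\text{as }r\to0 .
\end{equation}
Hausdorff content has positive upper density at $\cH^t$-almost every point of a set \cite[2.10.19]{Fe}. So \eqref{content} implies $\cH^t(S\cap\mathcal R)=0$, and the proposition follows.

Rescale so that $r=1$, and let $\Psi$ denote quantities which tend to zero with the original $r$. Take splitting maps on $B_{10}(x_j)\subset M_j$ and pass to a subsequential limit $b$. Over $\Zr$ the convergence is smooth on the local covers. If $E=|\nabla^2b|^2$ is computed on the limit of these covers, then
\[
\int_{B_8(x)\cap\Zr}\big(E+|P-id|\big)\,d\cH^n\le\Psi .
\]
We have $|\nabla P|^2\le CE$. For each Killing field $K$ along the orbits,
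\[
\nabla^2b_i(K,K)=|K|^2\langle\nabla\log|K|,\nabla b_i\rangle .
\]
Hence $|\nabla\log\ell|^2\le CE$ almost everywhere on $\{|P-id|\le1/2\}$. Fix a cutoff function $\chi$ on matrices, equal to $1$ near $id$ and supported where $|P-id|\le1/2$, and put
\[
f=\chi(P)\min\{1,(\log\ell+A)_+\}.
\]
This function is locally Lipschitz on $B_8(x)\cap\Zr$, and $|\nabla f|^2\le CE$ with $C$ independent of $A$. We choose $A$ so large that the average of $f$ on $B_2(x)$ is at least $1-\Psi$.

By Proposition \ref{convex} and \eqref{oneill}, $\Zr$ is geodesically convex and has nonnegative Ricci curvature. The proof of the segment inequality \cite{CC} therefore applies to it. Writing $f_s$ for the average of $f$ on $B_s(y)$, we obtain, for $y\in B_1(x)$ and $s\le1$,
\[
|f_s-f_{s/2}|\le Cs\fint_{B_{3s}(y)\cap\Zr}|\nabla f|\le C\Big(s^{2-n}\int_{B_{3s}(y)\cap\Zr}E\Big)^{1/2}.
\]
If $y\in S\cap\mathcal R$, then $f_1\ge1/2$, while $f_s=0$ for small $s$ by Lemma \ref{cusp}. Summing over dyadic scales, we find $s\le1$ such that
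\[
\int_{B_{3s}(y)\cap\Zr}E\ge c(n,\beta)\,s^t .
\]
The Vitali covering lemma now bounds the content in \eqref{content} by $C\int_{B_4(x)\cap\Zr}E\le\Psi$.
\end{proof}

Propositions \ref{rcd} and \ref{dimension} give part (3), so Theorem \ref{main} is proved.

\begin{proof}[Proof of Corollary \ref{slag}]
The fields $K_a$ are holomorphic and Hamiltonian, and their orbits are Lagrangian. So the fields $JK_a$ are horizontal, commute, and are locally the gradients of functions $\pi_a$ on $\Zr$. They descend to the coordinate vector fields of local coordinates $\xi^a$. If we order the $K_a$ so that $\Omega(K_1,\dots,K_n)>0$, two such charts differ by an element of $SL(n,\mathbb Z)\ltimes\R^n$. In these coordinates the metric is the symmetric matrix
\[
\langle K_a,K_c\rangle=\partial\pi_c/\partial\xi^a .
\]
Hence $\pi_a=\partial\varphi/\partial\xi^a$ for a function $\varphi$, and $\det D^2\varphi$ is the square of the covolume.

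For a polarized semistable maximal degeneration, the diameters of the metrics in $|\log|t||^{-1}c_1(L)$ are bounded above and below \cite{LiT}. By \cite{BL,Li2} the weak comparison property holds. By \cite{Li1} (see also \cite[Section 2]{Li2}), it follows that over an open subset of the essential skeleton the metrics converge smoothly, on local universal covers, to a semi-flat metric whose fibers are special Lagrangian tori, of size $|\log|t||^{-1}$ in $X_t$. The preimage of a small ball in this subset carries a definite fraction of the volume. So (A) holds with $\delta=|\log|t||^{-1}$, once the phase of the holomorphic volume form is normalized.
\end{proof}

We close with some comments on the hypotheses.

\begin{rem}
Theorem \ref{eps} contains a rigidity statement with no decay rate in it. Suppose that a $G$-manifold has $\R^n$ as an asymptotic cone, and that a definite fraction of the corresponding large balls is $(o(1),1)$-modelled on a calibrated lattice. Then it is flat. The Taub-NUT metric has holonomy $SU(2)$ and is asymptotically modelled on $\R^3\times S^1$, so the calibration cannot be omitted. Nor can the dependence of $\epsilon$ on $\cK$. In the limit of \cite{GW} the $24$ points under the nodal fibers have tangent cone $\R^2$, the lattices around them are calibrated but diverge, and the curvature over them is unbounded. The same example shows that the bound $n-2$ in Theorem \ref{main} is sharp.
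\end{rem}

\end{document}
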